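\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\1}{\sqrt{-1}\,}
\newcommand{\arrow}{\longrightarrow}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\par\noindent{\bf Proof:} }{\ $\blacksquare$\par\medskip}
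\newcommand{\step}[1]{\par\medskip{\bf Step #1.}}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Subvarieties of compact homogeneous\\[2mm] complex manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\Gamma$ be a cocompact lattice in a complex semisimple Lie group $G$. We show that every irreducible subvariety of $G/\Gamma$ is, after normalization, a bundle of compact orbits over a projective variety of general type whose dimension is at most the rank of $G$. This bound is attained. For $G$ simple, it follows that a proper subvariety of dimension greater than the rank lies in a compact orbit of a proper subgroup. We prove the corresponding structure theorem and rank bound for subvarieties of an arbitrary compact homogeneous complex manifold. The main step is an inequality on projective manifolds: the rank of an integrable holomorphic 1-form with values in a Lie algebra is at most the rank of the Lie algebra which it generates.
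\end{abstract}

{\small\tableofcontents}

\section*{Introduction}

By the theorem of Borel, Remmert and Tits (\cite{BR}, \cite{Tits}), a compact homogeneous complex manifold is a bundle over a flag manifold with fiber $G/\Gamma$, where $\Gamma$ is a cocompact lattice in a complex Lie group $G$. Its divisors were described by Grauert and Remmert (\cite{GR}), but much less is known in higher codimension. Verbitsky (\cite{V}) took up this question when the fiber is a torus. He proved that, under a positivity condition, an irreducible subvariety is either a union of fibers or a part of one fiber. Together with Ueno's theorem on subvarieties of tori (\cite{Ueno}), this settles the question for such manifolds.

In this paper the fiber is arbitrary. The essential new case is that of a semisimple $G$. Then $G/\Gamma$ has no divisors (\cite{HM}), and its only obvious subvarieties are compact orbits of subgroups and subvarieties of those orbits which are tori. It was recently found that there are others: compact quotients of $SL_2(\C)$ contain curves of genus at least 2 (\cite{BDHH}, \cite{LM}). One is led to ask how far a subvariety can be from an orbit.

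We show that the answer is governed by the rank. A subvariety of $G/\Gamma$ is fibered by compact orbits over a projective variety $Y$ of general type, and $\dim Y\leqslant\rk G$ (Theorem \ref{main}). For example, $SL_p(\C)$ has, for each prime $p$, a compact quotient of dimension $p^2-1$ in which all proper subvarieties have dimension at most $p-1$ (Corollary \ref{division}). A suitable form of the bound holds for every Lie group $G$, and for every compact homogeneous manifold (Theorem \ref{main-rel}).

For subvarieties of $G/\Gamma$, the fibration itself is a form of the Iitaka reduction studied by Huckleberry and Winkelmann (\cite{HW}, \cite{Win}). What is new in this case is the bound on its base. The fibration is elementary, and its relative version also recovers the main theorem of \cite{V}. The bound uses Simpson's non-abelian Hodge theory.

\section{Parallelizable manifolds and fibrations}

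\subsection{Subvarieties of parallelizable manifolds}

Throughout, $G$ is a connected complex Lie group with Lie algebra $\g$, and $\Gamma\subset G$ is a discrete cocompact subgroup. The quotients $G/\Gamma$ are exactly the compact complex manifolds with trivial tangent bundle (\cite{Wang}), and are called {\bf parallelizable}. The {\bf rank} of a Lie algebra is the dimension of its Cartan subalgebras. A {\bf compact orbit} is a subvariety of $G/\Gamma$ which is an orbit of a connected complex Lie subgroup of $G$. We write $Z^\nu$ for the normalization of a variety $Z$.

\begin{definition}\label{data}
Let $Z\subset G/\Gamma$ be an irreducible subvariety. After a translation, we assume that the coset of $1$ is a smooth point of $Z$. Let $\tilde Z\subset G$ be the irreducible component of the preimage of $Z$ which contains $1$.

The {\bf stabilizer} $N$ of $Z$ is the identity component of the group $\{g\in G \mid \tilde Zg=\tilde Z\}$, and $\fn$ is its Lie algebra. We put $\Gamma_Z=\{\gamma\in\Gamma\mid\tilde Z\gamma=\tilde Z\}$, so that $Z^\nu=\tilde Z^\nu/\Gamma_Z$.

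The {\bf Lie algebra of $Z$} is the subalgebra $\fl\subset\g$ generated by the values of the Maurer--Cartan form $dg\cdot g^{-1}$ on the smooth part of $\tilde Z$.
\end{definition}

The smooth part of $\tilde Z$ is connected, and is tangent to the right cosets of the connected subgroup $L$ with Lie algebra $\fl$. Hence it lies in $L$. In particular, $\Gamma_Z\subset L$ and $N\subset L$.

Our main theorem is the following.

\begin{theorem}\label{main}
Let $Z\subset G/\Gamma$ be an irreducible subvariety. Then $N/(N\cap\Gamma)$ is compact, $\fn$ is an ideal of $\fl$, and there is a locally trivial holomorphic fibration $Z^\nu\arrow Y$ with fiber $N/(N\cap\Gamma)$. Its base $Y$ is a normal projective variety of general type, possibly a point, and
\begin{equation}\label{bound}
\dim Y\leqslant\rk(\fl/\fn).
\end{equation}
If $G$ is semisimple, then $\fl$ and $\fn$ are reductive, and
\begin{equation}\label{bound-ss}
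\dim Y\leqslant\rk\g-\rk\fn.
\end{equation}
\end{theorem}

The proof is given in Section \ref{sec-stab}.

\begin{remark}
For a torus, the rank equals the dimension, and Theorem \ref{main} becomes Ueno's theorem \cite[Theorem 10.9]{Ueno}. In general, it is easy to see that the tangent spaces of $Y$ are abelian subalgebras of $\fl/\fn$. This is much weaker than \eqref{bound}: the algebra $\mathfrak{sl}_n$ has rank $n-1$, but contains abelian subalgebras of dimension $\lfloor n^2/4\rfloor$.
\end{remark}

\subsection{Homogeneous manifolds}

\begin{definition}
Let $Q\arrow X$ be a holomorphic principal $G$-bundle over a compact complex manifold. We call $\pi:M=Q/\Gamma\arrow X$ a {\bf parallelizable fibration}.
\end{definition}

When $G$ is a compact torus and $\Gamma$ is trivial, this is a principal toric bundle in the sense of \cite{V}. Every compact homogeneous complex manifold is a parallelizable fibration over a projective manifold. Indeed, write $M=A/H$ with $A$ a connected complex Lie group, and let $P$ be the normalizer of the identity component $H^0$. Then $X=A/P$ is a flag manifold (\cite{BR}, \cite{Tits}), and one takes $Q=A/H^0$, $G=P/H^0$ and $\Gamma=H/H^0$.

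\begin{theorem}\label{main-rel}
Let $\pi:M\arrow X$ be a parallelizable fibration with $X$ projective, and let $Z\subset M$ be an irreducible subvariety. Then there are a closed connected complex subgroup $N\subset G$ and a locally trivial holomorphic fibration $Z^\nu\arrow Y$ over $X$, with compact fiber $N/(N\cap\Gamma)$, such that:
\begin{enumerate}
\item[(i)] $Y$ is Moishezon, and the fiber of $Y\arrow X$ through a very general point of $Y$ is of general type;
\item[(ii)] $\dim Y-\dim\pi(Z)\leqslant\rk(\fl/\fn)$, where $\fl$ is the Lie algebra of the fiber of $Z\arrow X$ through a very general point of $Z$;
\item[(iii)] if $G$ is semisimple, then $\dim Y-\dim\pi(Z)\leqslant\rk\g-\rk\fn$.
\end{enumerate}
Here the fiber through a point means the irreducible component containing it.
\end{theorem}

This is also proven in Section \ref{sec-stab}.

\section{Quotients of semisimple groups}

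In this section $G$ is semisimple. We show that \eqref{bound} implies \eqref{bound-ss}, and then give applications and examples. We shall use Selberg's observation that the centralizer $C$ of a finite subset of $\Gamma$ has compact quotient $C/(C\cap\Gamma)$ (\cite[Lemma 1.14]{Rag}).

\subsection{Subvarieties and compact orbits}

\begin{lemma}\label{reductive}
In the notation of Definition \ref{data}, let $H$ be the Zariski closure of $\Gamma_Z$. Then $H$ is connected and reductive, $\tilde Z\subset H$, and $[\fh,\fh]\subset\fl\subset\fh$. In particular, $\fl$ is reductive and $\rk\fl\leqslant\rk\g$.
\end{lemma}

\begin{pf}
The group $\Gamma_Z$ is a quotient of $\pi_1(Z^\nu)$, so it has a finite system of generators $\delta\in\Gamma^s$. The orbit of $\delta$ under conjugation by $\Gamma$ is closed in $G^s$. Since $\Gamma$ is cocompact, its orbit under $G$ is closed as well. By Richardson's theorem \cite{Rich}, a tuple with closed orbit generates a group with reductive Zariski closure. Thus $H$ is reductive, and $G/H$ is affine.

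The map $\tilde Z^\nu\arrow G/H$ factors through the compact variety $Z^\nu$, hence is constant. This gives $\tilde Z\subset H$, and so $\Gamma_Z\subset L\subset H$. The connected group $L$ is therefore Zariski dense in $H$. It follows that $H$ is connected and, by Chevalley's theorem, $[\fh,\fh]=[\fl,\fl]$.
\end{pf}

An ideal $\fn$ of a reductive algebra $\fl$ is a direct summand, so $\rk(\fl/\fn)=\rk\fl-\rk\fn$. Hence \eqref{bound-ss} follows from \eqref{bound}. The rest of this section depends on Theorem \ref{main}, and is not used in its proof.

\begin{corollary}\label{orbits}
Let $G$ be simple. Every irreducible subvariety $Z\subsetneq G/\Gamma$ with $\dim Z>\rk\g$ lies in a compact orbit different from $G/\Gamma$. The largest dimension of a proper subvariety of $G/\Gamma$ is attained by a compact orbit.
\end{corollary}

\begin{pf}
By \eqref{bound-ss}, the stabilizer $N$ is non-trivial, and clearly $N\neq G$. Let $C$ be the identity component of the centralizer of the finitely generated group $N\cap\Gamma$. For $c\in C$, the map $n\mapsto ncn^{-1}$ is holomorphic on the compact manifold $N/(N\cap\Gamma)$, hence constant. Thus $C$ is the connected centralizer of $N$, and $NC$ is a subgroup whose orbit through the base point is compact. It is a proper subgroup, because it normalizes $N$. Since $\fn$ is a direct summand of $\fl$, we have $L\subset NC$, and $Z$ lies in this orbit.

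For the last assertion, it remains to find a compact orbit of dimension $\rk\g$. The lattice $\Gamma$ is Zariski dense, so it contains a regular semisimple element. Its connected centralizer gives such an orbit.
\end{pf}

\begin{corollary}\label{division}
Let $D$ be a central division algebra of prime degree $p$ over an imaginary quadratic field $k$. Let $\Gamma\subset SL_p(\C)$ be the cocompact lattice of elements of reduced norm 1 in an order of $D$. Then every proper subvariety of $SL_p(\C)/\Gamma$ has dimension at most $p-1$.
\end{corollary}

\begin{pf}
The group $H$ of Lemma \ref{reductive} is a $k$-subgroup of $SL_1(D)$. A maximal $k$-torus of $SL_1(D)$ comes from a field extension of degree $p$. The corresponding Galois group contains a $p$-cycle, so it acts irreducibly on the rational characters of the torus. Therefore every non-trivial $k$-torus is maximal.

If $H$ is a torus, then $\dim Z\leqslant p-1$. Otherwise $[H,H]$ is semisimple of rank $p-1$, hence equal to $SL_p(\C)$. Then $\fl=\g$ and $\fn=0$, and \eqref{bound-ss} applies.
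\end{pf}

\subsection{Sharpness}

By \cite{LM}, every compact quotient $SL_2(\C)/\Lambda$ contains a curve $C$ of genus at least 2. Its stabilizer is trivial, because a one-dimensional compact orbit is an elliptic curve. The product $C^r\subset SL_2(\C)^r/\Lambda^r$ then has trivial stabilizer and dimension $r$, which gives equality in \eqref{bound} and \eqref{bound-ss}.

Equality also occurs for simple groups of every rank. Take a number field with exactly one complex place and at least one real place. Let $\cal O$ be an order in a quaternion algebra over it, ramified at all real places, and let $\Lambda\subset\cal O$ be the group of elements of norm 1. The unitary group of the form $\sum\bar x_iy_i$ on ${\cal O}^r$ is a cocompact lattice $\Gamma\subset Sp_{2r}(\C)$ containing $\Lambda^r$. The image of $C^r$ in $Sp_{2r}(\C)/\Gamma$ has trivial stabilizer and dimension $r$.

\begin{remark}
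In these examples $\fl=\mathfrak{sl}_2^{\oplus r}$. We do not claim that \eqref{bound} is optimal when $\fl/\fn$ is simple of rank greater than 1.
\end{remark}

\section{Holomorphic forms with values in a Lie algebra}

In this section and the next, $X$ is a connected projective manifold of dimension $n$.

\begin{definition}
Let $\fl$ be a finite-dimensional complex Lie algebra. An {\bf $\fl$-system} on $X$ is a form $\theta\in H^0(X,\Omega^1)\otimes\fl$ with $[\theta,\theta]=0$ whose values generate $\fl$. Thus each $\fa_x:=\theta(T_xX)$ is an abelian subalgebra. The {\bf rank} $\rk\theta$ is the maximum of $\dim\fa_x$. The {\bf Gauss map} of $\theta$ is the rational map $x\mapsto\fa_x$.
\end{definition}

The bound \eqref{bound} will be deduced from the following theorem.

\begin{theorem}\label{rank}
Every $\fl$-system $\theta$ satisfies $\rk\theta\leqslant\rk\fl$.
\end{theorem}

In this section we reduce it to the case of a simple $\fl$.

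\subsection{The Gauss map}

By a general fiber of a rational map we mean a general fiber of the Stein factorization, taken after resolving the indeterminacy. The next two lemmas are the usual ingredients of Ueno's theorem.

\begin{lemma}\label{periods}
Let $\theta$ be a vector-valued holomorphic 1-form on $X$, and let $F$ be a general fiber of a rational map from $X$. Then the span of the values of $\theta$ on $TF$ does not depend on $F$.
\end{lemma}

\begin{pf}
A holomorphic 1-form on $F$ with zero periods vanishes. Hence this span is the complex span of the periods of $\theta$ on $F$. Since $\theta$ is closed on $X$, the periods are locally constant in a smooth family of fibers.
\end{pf}

\begin{lemma}\label{gauss}
Let $\theta$ be an $\fl$-system, and let $\fc(\theta)$ be the intersection of all $\fa_x$ of maximal dimension. Then $\fc(\theta)$ is central in $\fl$. At a general point, the tangent space to the fiber of the Gauss map is $\theta^{-1}(\fc(\theta))$.
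\end{lemma}

\begin{pf}
The space $\fc(\theta)$ commutes with the values of $\theta$, so it is central. On a general fiber $F$ of the Gauss map, $\fa_x$ is constant and contains the values of $\theta$ on $TF$. By Lemma \ref{periods}, these values lie in $\fc(\theta)$.

Conversely, near a general point, a primitive of $\theta$ maps $X$ onto a submanifold of $\fl$ with tangent spaces $\fa_x$. This submanifold is preserved by small translations along $\fc(\theta)$. Hence the Gauss map is constant along $\theta^{-1}(\fc(\theta))$.
\end{pf}

\subsection{Reduction to simple Lie algebras}

\begin{proposition}\label{reduction}
If Theorem \ref{rank} holds for simple Lie algebras, then it holds in general.
\end{proposition}

\begin{pf}
We use induction on $\dim\fl$. If $\fl$ is semisimple, we add the inequalities for its simple factors. If $\fl$ has center $\mathfrak z\neq0$, then
\[
\rk\theta\leqslant\rk(\fl/\mathfrak z)+\dim\mathfrak z=\rk\fl.
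\]
In the remaining case, $\fl$ has trivial center and contains a minimal non-zero abelian ideal $\fv$. Let $\bar\theta$ be the induced $\fl/\fv$-system. Since $\rk(\fl/\fv)\leqslant\rk\fl$, it suffices to show that $\fa_x\cap\fv=0$ for general $x$.

Write $\fc(\bar\theta)=\fu/\fv$. Then $[\fl,\fu]\subset\fv$, and $\fu=(\fa_x\cap\fu)+\fv$ for general $x$. By Schur's lemma, $\fu$ acts on $\fv$ by scalars. If this action is non-zero, some element of the abelian algebra $\fa_x$ acts invertibly on $\fv$, and so $\fa_x\cap\fv=0$.

Otherwise $\fu$ is abelian. Let $F$ be a general fiber of the Gauss map of $\bar\theta$. By Lemma \ref{gauss}, $T_xF=\theta^{-1}(\fu)$ at a general point. Hence $\theta(T_xF)=\fa_x\cap\fu$, and this space commutes with $\fa_x+\fu$, which is constant along $F$. Therefore the span $W$ of the values of $\theta$ on $TF$ commutes with $\fa_x$ for general $x\in F$. By Lemma \ref{periods}, $W$ is independent of $F$. It follows that $W$ is central, so $W=0$ and $\fa_x\cap\fu=0$.
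\end{pf}

\section{Twisting of Higgs bundles}

We now prove Theorem \ref{rank} for a simple Lie algebra $\g$ of rank $r$. The statement is obvious when the values of $\theta$ are semisimple, but they may even be all nilpotent. We shall deform $\theta$ as a Higgs field, and show that a general deformation has no non-zero nilpotent values at a general point of $X$.

Bounds by the rank for non-rigid representations of $\pi_1(X)$ appear in the factorization theorems of Zuo and Katzarkov (\cite{Zuo}, \cite{Kat}), which rely on harmonic maps to buildings. The flat connections $d+t\theta$ give such representations, so the simple case of Theorem \ref{rank} is close to their results. The proof below is independent of them.

\subsection{Deformations of Higgs bundles}

Fix a projective embedding of $X$ and a K\"ahler form $\omega$ in the hyperplane class. By a {\bf Higgs bundle} $q=(E,\varphi)$ we mean the adjoint bundle $E$ of a principal bundle under the adjoint group of $\g$, with a form $\varphi\in H^0(E\otimes\Omega^1)$ such that $[\varphi,\varphi]=0$. Traces, adjoints and eigenvalues are taken in $\operatorname{End}E\supset E$. We write $tq=(E,t\varphi)$.

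We only consider Higgs bundles which have vanishing rational Chern classes and are stable as Higgs vector bundles. A $\g$-system gives such an object, $q_0=(\g\otimes{\cal O}_X,\theta)$. Indeed, a saturated subsheaf of degree $\geqslant0$ in a trivial bundle is a constant subspace, and a constant subspace preserved by $\theta$ is an ideal of $\g$.

We use the following results of Simpson (\cite[\S\S1--2]{S1}, \cite[\S\S7, 9, 10]{S2}; see also \cite{GM}, \cite{F3}).

\begin{enumerate}
\item[(S1)] Each $q$ has a harmonic metric, for which $x\mapsto-x^*$ is an antilinear automorphism of $E$. It varies smoothly in families. The operators $D''=\bar\partial+\varphi$ and $D'=\partial+\varphi^*$ on $E$-valued forms have the same Laplacian. We denote the spaces of harmonic forms by $H^i$, and identify them with the cohomology of $D''$. An infinitesimal deformation of $q$ has a representative $\alpha=\alpha^{0,1}+\alpha^{1,0}\in H^1$. It changes $\bar\partial$ by $\alpha^{0,1}$ and $\varphi$ by $\alpha^{1,0}$, and preserves the harmonic metric to first order.
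\item[(S2)] Higgs bundles framed at a point have a fine quasi-projective moduli scheme. The Kuranishi space of $q$ is isomorphic to the cone $\{\alpha\in H^1\mid[\alpha,\alpha]=0\text{ in }H^2\}$, compatibly with the identification of both tangent spaces with $H^1$.
\item[(S3)] If $E$ is semistable as a vector bundle, then the $L^2$-norm of $t\varphi$ in the harmonic metric of $tq$ tends to $0$ as $t\to0$. This is the continuity of the non-abelian Hodge correspondence at the point $(E,0)$ of the moduli space.
\end{enumerate}

Let $\lambda$ be a closed real $(n-1,n-1)$-form on $X$, or on a projective manifold generically finite over $X$. For $\alpha,\beta\in H^1$ put
\begin{gather*}
\Omega_\lambda(\alpha,\beta)=\int\tr(\alpha\wedge\beta)\wedge\lambda,\qquad
f_\lambda(q)=\1\int\tr(\varphi\wedge\varphi^*)\wedge\lambda,\\
J\alpha=(\alpha^{1,0})^*-(\alpha^{0,1})^*.
\end{gather*}
The form $\Omega_\lambda$ can be computed on any $D''$-closed representatives. Note that $\varphi$ itself is $D''$-closed. By (S1),
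\begin{equation}\label{df}
df_\lambda(\alpha)=2\re\bigl(\1\Omega_\lambda(\varphi,J\alpha)\bigr).
\end{equation}
We write $\Omega$ for $\Omega_{\omega^{n-1}}$. We have $J^2=-1$, and $\1\Omega(\alpha,J\beta)$ is a positive multiple of the $L^2$ scalar product.

Call $q$ {\bf smooth} if its reduced Kuranishi space is smooth, and denote the tangent space of the latter by $T_q\subset H^1$. The following lemma is part of the hyperk\"ahler structure of \cite{F3}.

\begin{lemma}\label{J}
If $q$ is smooth, then $JT_q=T_q$. Hence $\Omega$ is non-degenerate on $T_q$, and $T_q=V\oplus JV$ for every Lagrangian subspace $V\subset T_q$.
\end{lemma}

\begin{pf}
The map which sends a form $\beta$ of type $(i,j)$ to $(-1)^{i+1}\beta^*$ is an antilinear isometric automorphism of the graded Lie algebra of $E$-valued forms. It conjugates $D''$ to $-D'$, so it commutes with the harmonic projection. In degree 1 it equals $J$. Thus $J$ preserves the cone of (S2). When the reduced cone is smooth, it is the linear space $T_q$. Finally, an $\Omega$-isotropic subspace $V$ is orthogonal to $JV$.
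\end{pf}

\subsection{Additive cocycles on the spectral variety}

The following construction is a version of Hitchin's twisting by line bundles on the spectral cover (\cite{Hit}). We use only flat twists, so it needs no assumption on the singularities of the cover or on the Jordan type of $\varphi$.

Let $\Sigma\subset T^*X$ be the set of joint eigenvalues of $\varphi$. It is compact and finite over $X$. Each fiber $E_x$ is the sum of the generalized eigenspaces $E_p$, $p\in\Sigma_x$, and $[E_p,E_{p'}]\subset E_{p+p'}$.

\begin{definition}
Let $U\subset X$ be open. A function $c$ on $\Sigma|_U$ is {\bf additive} if $c(p+p')=c(p)+c(p')$ whenever $p$, $p'$ and $p+p'$ lie in the same set $\Sigma_x$. We denote by $\cal A$ the sheaf on $X$ of locally constant additive functions with values in $\Z$.
\end{definition}

An additive function on $\Sigma_x$ extends to a locally constant function near $\Sigma_x$, which is additive over a small neighbourhood of $x$ by continuity. So the stalk ${\cal A}_x$ consists of all additive functions $\Sigma_x\arrow\Z$, and the analogous sheaf of real functions is ${\cal A}\otimes\R$. Since $X$ is compact,
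\begin{equation}\label{rational}
H^1(X,{\cal A}\otimes\R)=H^1(X,{\cal A})\otimes\R.
\end{equation}

For a locally constant additive function $c$, let $c(\varphi)$ be the operator which acts on $E_p$ as the scalar $c(p)$. Locally it is a linear combination of spectral projectors, so it is holomorphic. It is a derivation of $E$, and it commutes with $\varphi$.

Let $c^1,\dots,c^s$ be \v Cech 1-cocycles of $\cal A$ on a finite cover $\{U_\mu\}$, and let $z\in(\C^*)^s$. Gluing the bundles $E|_{U_\mu}$ by the automorphisms $\prod_a z_a^{c^a_{\mu\nu}(\varphi)}$, we obtain a Higgs bundle $q^z$, which we call a {\bf twist} of $q$. Twisting has the following properties.

\begin{enumerate}
\item[(T1)] The twist $q^z$ is locally isomorphic to $q$. Twisting is invertible, and commutes with rescaling of the Higgs field.
\item[(T2)] The gluing maps preserve saturated $\varphi$-invariant subsheaves. The degrees of these subsheaves and the Chern classes of $E$ are constant in $z$ by continuity. Hence $q^z$ is again stable, with vanishing Chern classes.
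\item[(T3)] After a slight shrinking of the cover, the $c^a$ extend to additive cocycles for all nearby members of any family containing $q$. Hence twisting identifies the reduced Kuranishi spaces of $q$ and $q^z$. In particular, if $q$ is smooth, so are all $tq^z$, $t\in\C^*$.
\end{enumerate}

For $t>0$, put ${\cal T}_t=\{tq^z\mid z\in(S^1)^s\}$. Let $\{\rho_\nu\}$ be a partition of unity subordinate to the cover. The tangent space to ${\cal T}_t$ at any of its points consists of the classes of the $(0,1)$-forms
\begin{equation}\label{ac}
a_c|_{U_\mu}=\1\sum_\nu c_{\mu\nu}(\varphi)\,\bar\partial\rho_\nu,
\end{equation}
where $c$ is a real linear combination of $c^1,\dots,c^s$.

\subsection{The twists form a Lagrangian torus}

Let $R$ be an irreducible component of the moduli scheme of (S2) containing $q_0$, with its reduced structure.

\begin{proposition}\label{lagr}
A general $q\in R$ is smooth, and the cocycles $c^1,\dots,c^s$ can be chosen so that the following holds. For all $t>0$ and all $q'\in{\cal T}_t$, the tangent space $V$ to ${\cal T}_t$ at $q'$ is a complex Lagrangian subspace of $T_{q'}$.
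\end{proposition}

\begin{pf}
A general $q$ is a smooth point of $R$ and lies on no other component, so it is smooth in the above sense. Write $\dim T_q=2m$.

Let $h$ be the Hitchin map, which sends a point of $R$ to the characteristic polynomial of its Higgs field. Let $B\subset h(R)$ be a smooth variety which is Zariski open in the closure of $h(R)$; we shall shrink it when needed. We assume that $b=h(q)$ lies in $B$, and that $h$ is a submersion at $q$.

\step{1} We show that $\dim B\geqslant m$. It suffices to prove that $\Omega$ vanishes on the fiber $F$ of $h$ near $q$. The argument follows Laumon's proof that the nilpotent cone is isotropic (\cite{Lau}).

Up to a factor, $\Omega$ is given by integration over a curve $C$ which is a finite cover of a smooth linear section of $X$. We choose $C$ so that the eigenvalues of $\varphi$ become single-valued 1-forms $\eta_1,\dots,\eta_{\dim\g}$ on $C$. They are the same for all points of $F$. The kernels of the products $(\varphi-\eta_1)\cdots(\varphi-\eta_i)$ form a filtration of the universal bundle on $C\times F$ by saturated subsheaves. The Higgs field acts on its $i$-th quotient as $\eta_i$.

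These subsheaves are subbundles outside a set of codimension at least 2, which does not dominate $F$. Near a general point of $F$, choose a smooth trivialization of the family which preserves the filtration. For a tangent vector $\alpha$ to $F$, the form $\alpha^{0,1}$ then preserves the filtration, and $\alpha^{1,0}$ strictly lowers it. Hence $\tr(\alpha\wedge\beta)=0$ on $C$ for any two such vectors. By continuity, $\Omega$ vanishes on $F$ at $q$ as well.

\step{2} We attach holomorphic 1-forms to each $v\in T_bB$. Consider the variety of tuples $(b',x,p_1,\dots,p_{\dim\g})$, where the $p_i\in T_x^*X$ are the roots of the polynomial $b'\in B$ at $x$. It is finite over $B\times X$. Let $\cal X$ be a resolution of a component which dominates $B\times X$. After shrinking $B$, the map ${\cal X}\arrow B$ is smooth and projective, and each component of its fiber $\tilde X$ over $b$ is generically finite over $X$.

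Let $\eta_i$ be the pullback of the tautological 1-form of $T^*X$ under $p_i:{\cal X}\arrow T^*X$. Define
\[
\dot\eta_i=(\iota_\xi d\eta_i)|_{\tilde X},
\]
where $\xi$ is a local holomorphic lift of $v$. Holomorphic forms on $\tilde X$ are closed, so this does not depend on the lift. Thus $\dot\eta_i$ is a global holomorphic, hence closed, 1-form on $\tilde X$. Where ${\cal X}\arrow B\times X$ is \'etale, it is the derivative of $p_i$ along $v$ with $x$ fixed. In particular, if $v\neq0$, then some $\dot\eta_i$ is non-zero.

\step{3} We show that the forms $\dot\eta_i$ come from an additive cocycle on $\Sigma$. Let ${\cal Z}_{ijk}$ be the set of triples $(y,y',y'')\in{\cal X}^3$ which lie over one point of $B\times X$ and satisfy
\[
p_i(y)+p_j(y')=p_k(y'').
\]
Let $Z_{ijk}$ be its fiber over $b$. Stratify ${\cal Z}_{ijk}$ by smooth varieties; after shrinking $B$, all strata are smooth over $B$. The form $\eta_i(y)+\eta_j(y')-\eta_k(y'')$ vanishes on each stratum. Choosing a lift of $v$ tangent to the stratum, we find that $\dot\eta_i(y)+\dot\eta_j(y')-\dot\eta_k(y'')$ vanishes on each stratum of $Z_{ijk}$. Therefore:
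\begin{enumerate}
\item[$(*)$] if $u_i,u_j,u_k$ are local primitives of $\dot\eta_i,\dot\eta_j,\dot\eta_k$, then the function $u_i(y)+u_j(y')-u_k(y'')$ is locally constant on $Z_{ijk}$.
\end{enumerate}

The adjoint representation has the eigenvalue zero, so $p_o\equiv0$ for some index $o$. Fix $x\in X$, and let $K$ be a connected component of the fiber of $\tilde X$ over $x$. The map $p_i$ is constant on $K$. Hence $K\times\{y\}\times\{y\}\subset Z_{ioi}$ for $y\in K$. By $(*)$, the local primitives of $\dot\eta_i$ are locally constant on $K$. It follows that $\dot\eta_i$ has a primitive $u_i^x$ over a neighbourhood $U_x$ of $x$ which vanishes on the whole fiber over $x$.

By $(*)$ and the properness of $Z_{ijk}\arrow X$, we may shrink $U_x$ so that
\[
u_i^x(y)+u_j^x(y')=u_k^x(y'')\quad\text{on } Z_{ijk}|_{U_x},\text{ for all } i,j,k.
\]
The case $i=j=k=o$ gives $u_o^x=0$. The case $j=o$ then shows that $u_i^x=u^x\circ p_i$ for a single function $u^x$ on $\Sigma|_{U_x}$, and the general case shows that $u^x$ is additive.

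The maps $p_i$ together form a proper surjection onto $\Sigma$. Hence the differences $u^x-u^{x'}$ are locally constant on $\Sigma$. Passing to a finite subcover, we obtain a cocycle
\[
c(v)_{\mu\nu}=\re(u^\mu-u^\nu)
\]
of ${\cal A}\otimes\R$, whose class depends $\R$-linearly on $v$. By \eqref{rational}, we can choose cocycles $c^1,\dots,c^s$ of $\cal A$ whose classes span a real space containing the classes of all $c(v)$.

\step{4} Let $q'=tq^z\in{\cal T}_t$, and let $v\neq0$. Take a curve in $R$ through $q$ whose image in $B$ has velocity $v$. Twisting and rescaling it, we obtain a vector $\beta\in T_{q'}$ along which the eigenvalues have derivatives $t\dot\eta_i$.

For a locally constant $c$, we have $\tr(c(\varphi)\varphi)=\sum_i c(p_i)\eta_i$. The derivative of a spectral projector is off-diagonal, so its product with $\varphi$ has trace zero. Differentiating, we get
\[
\tr\bigl(c(\varphi)\beta^{1,0}\bigr)=t\sum_i c(p_i)\,\dot\eta_i.
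\]
By \eqref{ac}, the number $\Omega(a_{c(v)},\beta)$ is therefore a non-zero multiple of $\sum_i\int_{\tilde X}\gamma_i\wedge\dot\eta_i\wedge\omega^{n-1}$, where
\[
\gamma_i=\sum_\nu c(v)_{\mu\nu}(p_i)\,d\rho_\nu
=\re\Bigl(\dot\eta_i-d\sum_\nu\rho_\nu u_i^\nu\Bigr).
\]
By Stokes' theorem, this sum equals
\[
\frac12\sum_i\int_{\tilde X}\overline{\dot\eta_i}\wedge\dot\eta_i\wedge\omega^{n-1},
\]
which is non-zero by Step 2.

Thus $v\mapsto[a_{c(v)}]$ is an injective $\R$-linear map from $T_bB$ to $V$. By Step 1, $\dim_\R V\geqslant2m$. On the other hand, the complex span of $V$ is isotropic, because the forms \eqref{ac} have type $(0,1)$. By (T3) and Lemma \ref{J}, its complex dimension is at most $m$. Hence $V$ is complex and Lagrangian.
\end{pf}

\subsection{Minimizing over the torus}

We can now finish the proof of Theorem \ref{rank}. Choose a general $q=(E,\varphi)\in R$ and cocycles as in Proposition \ref{lagr}. Semistability is an open condition and the bundle of $q_0$ is trivial, so we may assume that $E$ is semistable. It suffices to show that $\varphi:T_xX\arrow E_x$ has rank at most $r$ for all $x$. Indeed, this condition is closed on $R$, so it then holds for $q_0$.

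\step{1} Take a connected component of $\tilde X$, and let $k$ be the generic dimension of the span of the forms $\eta_i$ on it. The semisimple parts of commuting elements of $\g$ lie in a common Cartan subalgebra, so $k\leqslant r$. If $k=n$, there is nothing to prove. Otherwise put
\[
\kappa=\1\sum_i\eta_i\wedge\bar\eta_i,\qquad\lambda=\kappa^k\wedge\omega^{n-k-1}.
\]
The form $\lambda$ is closed and semipositive, and $\eta_i\wedge\lambda=0$ for all $i$. The function $f_\lambda$ is non-negative. It vanishes at a Higgs bundle only if the Higgs field vanishes on $\bigcap_i\ker\eta_i$ at a general point, and such a field has rank at most $k$. By (T1), it is therefore enough to show that
\[
\mu(t):=\min_{{\cal T}_t}f_\lambda
\]
is zero. The minimum exists because $(S^1)^s$ is compact.

\step{2} Let $q'=(E',\varphi')\in{\cal T}_t$ be a point of minimum, and let $V$ be the tangent space to ${\cal T}_t$ at $q'$. Since $V$ is complex, \eqref{df} gives $\Omega_\lambda(\varphi',JV)=0$. We also have $\Omega_\lambda(\varphi',V)=0$, because $\tr(\varphi'\wedge a_c)$ lies in the ideal generated by the $\eta_i$. By Proposition \ref{lagr} and Lemma \ref{J}, $T_{q'}=V\oplus JV$. Hence
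\begin{equation}\label{crit}
\Omega_\lambda(\varphi',T_{q'})=0.
\end{equation}

\step{3} For $\tau>0$, rescaling identifies $T_{q'}$ with $T_{\tau q'}$ by the map $\alpha\mapsto\alpha^{0,1}+\tau\alpha^{1,0}$ on $D''$-closed forms. Therefore \eqref{crit} holds at all points $\tau q'$. By \eqref{df} and Lemma \ref{J}, all these points are critical for $f_\lambda$, so $f_\lambda(\tau q')$ is independent of $\tau$. Since $\tau q'\in{\cal T}_{\tau t}$, we obtain $\mu(\tau t)\leqslant\mu(t)$ for all positive $\tau$ and $t$. Thus $\mu$ is constant.

Finally, $\Sigma$ is compact, so $\kappa$ is bounded by a multiple of the pullback of $\omega$. By (S3),
\[
0\leqslant\mu(t)\leqslant f_\lambda(tq)\leqslant\mathrm{const}\cdot\|t\varphi\|^2_{L^2}\arrow0\qquad(t\to0).
\]
Hence $\mu=0$. This proves Theorem \ref{rank} for simple Lie algebras and, by Proposition \ref{reduction}, for all Lie algebras. $\blacksquare$

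\section{The quotient by the stabilizer}\label{sec-stab}

\subsection{Jets of a subvariety}

Let $M=Q/\Gamma\arrow X$ be a parallelizable fibration, $Z\subset M$ an irreducible subvariety, and $\tilde Z\subset Q$ an irreducible component of its preimage. Let $S\subset G$ be the closed complex subgroup of elements preserving $\tilde Z$. Let $N$ be its identity component, and put $\Gamma_Z=S\cap\Gamma$. When $X$ is a point, this agrees with Definition \ref{data}.

The next proposition separates orbits by jets, as in Cartan's equivalence method; compare \cite{Dum}.

\begin{proposition}\label{jets}
The quotient $Y=\tilde Z^\nu/N\Gamma_Z$ is a compact normal variety, and $Z^\nu\arrow Y$ is a locally trivial holomorphic fibration with compact fiber $N/(N\cap\Gamma)$. If $X$ is projective, then $Y$ is Moishezon. If $X$ is K\"ahler, then $Y$ is of Fujiki class C.
\end{proposition}

\begin{pf}
The subgroup $N\Gamma_Z$ is open in $S$, hence closed in $G$. So $Q\arrow Q/N\Gamma_Z$ is a holomorphic principal bundle. The variety $\tilde Z$ is the preimage of a subvariety of its base, and $Y$ is the normalization of this subvariety. Therefore $Z^\nu=\tilde Z^\nu/\Gamma_Z$ is a bundle over $Y$ with fiber $N\Gamma_Z/\Gamma_Z=N/(N\cap\Gamma)$. The base and the fiber are compact, because $Z^\nu$ is.

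The bundle of $k$-jets of holomorphic functions on $Q$ is $G$-equivariant. It is thus the pullback of a vector bundle ${\cal J}_k$ on $X$. The $k$-jets of functions on $\tilde Z$ form a coherent quotient of this pullback. This defines an $S$-invariant meromorphic map $\psi_k$ from $\tilde Z$ to a Grassmann bundle of ${\cal J}_k$, and $\psi_k$ descends to $Y$.

Choose a smooth point $y\in\tilde Z$ at which all $\psi_k$ have maximal rank. The germs at $y$ of the fibers of the $\psi_k$ are smooth and decreasing, so they stabilize. Let $F$ be a small connected manifold representing the limit germ. By analytic continuation, all $\psi_k$ are constant on $F$. A point of $F$ has the form $yg$, with $g\in G$ close to $1$. At this point, $\tilde Z$ and $\tilde Zg$ have the same jets of all orders, so they coincide, and $g\in N$.

Hence $\psi_k$ has generic rank $\dim Y$ for large $k$. In other words, $Y$ is generically finite over a subvariety of a Grassmann bundle over $X$. This implies the last two assertions; for the properties of class C, see \cite{F1}.
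\end{pf}

\begin{remark}
This gives a short proof of the main theorem of \cite{V}. Let $M\arrow X$ be a compact principal bundle under a torus $T$. Suppose it is Q-positive, so that for each proper subtorus $N$, some K\"ahler form of $X$ becomes exact on $M/N$. If $Z$ is not $T$-invariant, its stabilizer $N$ is proper, and $Y$ maps to $M/N$. The pullback of this form to a K\"ahler model of $Y$ is exact and semipositive, hence zero. Thus $Z$ lies in one fiber.
\end{remark}

\subsection{Proof of Theorem \ref{main}}

The fibration $Z^\nu\arrow Y$ is given by Proposition \ref{jets}, and $Y$ is Moishezon. Let $Y'\arrow Y$ be a resolution with $Y'$ projective.

\step{1} We show that $\fn$ is an ideal of $\fl$. Let $w$ be a generator of the line $\Lambda^{\dim N}\fn\subset\Lambda^{\dim N}\g$. The group $\Gamma_Z$ normalizes $N$ and its lattice $N\cap\Gamma$. Hence it preserves the Haar measure of $N$, and multiplies $w$ by numbers of modulus 1. So the plurisubharmonic function $g\mapsto\|\Ad(g)w\|^2$ descends from $\tilde Z^\nu$ to $Z^\nu$, and is constant. A holomorphic map of constant norm is constant, so $\Ad(g)w=w$ on $\tilde Z$. Thus $\tilde Z$ lies in the normalizer $G_1$ of $N$, and $\fl$ normalizes $\fn$.

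\step{2} By Step 1, $Y$ is the normalization of a subvariety of $G_1/N\Gamma_Z$. The tangent bundle of this manifold is trivialized by the right-invariant Maurer--Cartan form of $G_1/N$. Let $\theta$ be the pullback of this form to $Y'$. It is injective on a general tangent space, and its values generate $\fl/\fn$. Since $Y'$ is projective, $d\theta=0$, and the Maurer--Cartan equation gives $[\theta,\theta]=0$. So $\theta$ is an $\fl/\fn$-system of rank $\dim Y$. Now Theorem \ref{rank} gives \eqref{bound}, and Lemma \ref{reductive} gives the assertions about semisimple $G$.

\step{3} We show that $Y$ is of general type. Let $\fn'\subset\fl$ be the preimage of $\fc(\theta)$. By Lemma \ref{gauss}, it is an ideal. The right-invariant vector fields from $\fn'$ are tangent to $\tilde Z$. The smooth part of $\tilde Z$ lies in $L$, which normalizes $\fn'$, so the same holds for the left-invariant vector fields. Their flows are right translations, hence $\fn'=\fn$ and $\fc(\theta)=0$.

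By Lemma \ref{gauss}, the Gauss map of $\theta$ is generically finite. Its Pl\"ucker coordinates are sections of the canonical bundle of $Y'$, so $Y'$ is of general type.

\step{4} It remains to show that $Y$ is projective. Let $A$ be the quotient of the Albanese variety of $Y'$ by the largest subtorus on which the components of $\theta$ vanish. A connected subvariety of $Y'$ is contracted to a point in $A$ if and only if $\theta$ vanishes on it. This happens if and only if it is contracted in $Y$. Since $Y$ is normal, the map $Y'\arrow A$ descends to a finite morphism from $Y$ to the abelian variety $A$. Hence $Y$ is projective. $\blacksquare$

\subsection{Proof of Theorem \ref{main-rel}}

We take $N$ and $Y$ from Proposition \ref{jets}. We have to compare $N$ with the stabilizer of a very general fiber of $Z\arrow X$.

There are only countably many closed connected complex subgroups $N'\subset G$ with $N'/(N'\cap\Gamma)$ compact. Indeed, the corresponding orbit in $G/\Gamma$ has trivial normal bundle, so a section of this bundle which vanishes at the base point is zero. The orbit is therefore isolated among the compact subspaces passing through the base point. Our claim follows, because the Douady space of $G/\Gamma$ has countably many irreducible components (\cite{F2}).

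For each such $N'$, the points where the $N'$-orbit is tangent to $\tilde Z$ form a closed analytic subset of the smooth part of $\tilde Z$. This subset is proper unless $N'\subset N$. Let $y\in\tilde Z$ be a point outside all these proper subsets, lying over a smooth point of $Z$ where $\pi|_Z$ has maximal rank.

Identify the fiber of $Q$ through $y$ with $G$ by $g\mapsto yg$, and let $Z_y\subset G/\Gamma$ be the fiber of $Z\arrow X$ through the image of $y$. Its stabilizer $N'$ contains $N$. By Theorem \ref{main}, $N'/(N'\cap\Gamma)$ is compact, and clearly $yN'\subset\tilde Z$. By the choice of $y$, we get $N'=N$.

Consequently, the variety which Theorem \ref{main} attaches to $Z_y$ is the normalization of the corresponding fiber of $Y\arrow X$. Its dimension is $\dim Y-\dim\pi(Z)$, and (i)--(iii) follow from Theorem \ref{main}. $\blacksquare$

\end{document}
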